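\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Spec}{Spec}
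\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}

\title[Quiver varieties and Hilbert schemes of threefolds]{Quiver Varieties and Singularities of Hilbert Schemes of Points on Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Take a finite subscheme of a smooth threefold, and suppose that it lies on a surface with Kleinian singularities. We determine the singularity of the Hilbert scheme of the threefold at this point. Up to a smooth factor, it is the quotient of a deformed Nakajima quiver variety of type $ADE$ by the Weyl group. The result extends to Quot schemes and to commuting triples of matrices. The local models are indexed by dominant weights, and every dominant weight of every $ADE$ root system occurs. As a consequence, the local intersection cohomology of these schemes is a space of Weyl group invariants in the cohomology of a quiver variety.
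\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nakajima quiver varieties \cite{Nak94} describe moduli of sheaves on symplectic surfaces, even on singular ones. For a Kleinian singularity $\C^2/\Gamma$, the reduced scheme underlying $\Hilb^n(\C^2/\Gamma)$ is a quiver variety \cite{CGGS,CY}, and Gammelgaard \cite{Gam} found a bijection of the same kind for framed sheaves of higher rank. Much less is known about the Hilbert schemes of points of a smooth \emph{threefold}. They are singular from four points on, and few of their singularities have been identified. In this paper we show that quiver varieties also govern these singularities, at every subscheme that lies on a Kleinian surface.

Let $\Gamma\subset\SL_2(\C)$ be a nontrivial finite subgroup. The McKay correspondence attaches to it an $ADE$ root system, with simple roots $\alpha_1,\dots,\alpha_s$, fundamental weights $\omega_1,\dots,\omega_s$, Cartan subalgebra $\hh$ and Weyl group $W$. It also labels the indecomposable maximal Cohen--Macaulay modules on the singularity as $M_0=\OO,M_1,\dots,M_s$.

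Given a dominant weight $\lambda$, let $\mu$ be the smallest dominant weight congruent to $\lambda$ modulo the root lattice. It is zero or minuscule. Write
\begin{equation}\label{eq:vw}
\lambda=\sum \bw_i\omega_i=\mu+\sum \bv_i\alpha_i .
\end{equation}
The vectors $\bv,\bw$ define an affine quiver variety $\MM_0(\lambda)$ of finite type, its symplectic resolution $\MM(\lambda)$, and a deformation $\MM_\hh(\lambda)\to\hh$ of $\MM_0(\lambda)$. The stabiliser $W_\mu$ of $\mu$ acts on this deformation, as we explain in Section~\ref{sec:quotients}. Our local models are the affine cones
\[ \NN(\lambda)\coloneqq \MM_\hh(\lambda)/W_\mu . \]
For instance, if $\lambda=l\omega_1$ in type $A_{l-1}$, then $\NN(\lambda)\to\hh/W$ is the adjoint quotient of $\mathfrak{sl}_l$.

Now let $T$ be a smooth threefold, and let $S\cong\C[[x,y,z]]$ be its completed local ring at a point, with maximal ideal $\mm$. A point of $\Quot^n(\OO_T^{r})$ supported there is a surjection $q\colon S^r\to N$ onto a module of length $n$.

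\begin{definition}\label{def:kleinian}
A \emph{Kleinian matrix} for $q$ is an $r\times r$ matrix $\phi$ over $S$ such that $q\circ\phi=0$ and $X=\Spec S/(\det\phi)$ is a Kleinian singularity. Let $K$ be the kernel of $\coker\phi\to N$, and let $\bw_i$ be the multiplicity of $M_i$ in the second syzygy of $K$ over $\OO_X$. The \emph{weight} of $(q,\phi)$ is $\lambda=\sum_{i\ge1}\bw_i\omega_i$.
\end{definition}

For $r=1$, a Kleinian matrix is the equation of a Kleinian surface containing the subscheme. One exists for every ideal of log canonical threshold greater than $1$, and in particular whenever $n\le 9$ (Proposition~\ref{prop:lct}).

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $T$ be a smooth threefold.
\begin{enumerate}
\item Suppose that $q\in\Quot^n(\OO_T^r)$ has a Kleinian matrix of weight $\lambda$. Then the scheme $\Quot^n(\OO_T^r)$ at $q$ is smoothly equivalent to $\NN(\lambda)$ at its vertex, and $2n\ge(\lambda,\lambda)-(\mu,\mu)$.
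\item Every dominant weight $\lambda$ of every $ADE$ root system occurs in this way, with $2n=(\lambda,\lambda)-(\mu,\mu)$. It occurs on $\Hilb^n(T)$ if it lies in the root lattice, and on $\Quot^n(\OO_T^2)$ otherwise.
\end{enumerate}
\end{theorem}

Thus the periodic tail of one free resolution on a surface determines the singularity of the Quot scheme of the threefold.

\begin{corollary}\label{cor:main}
At a point $q$ with a Kleinian matrix of weight $\lambda$, the scheme $\Quot^n(\OO_T^r)$ is normal and Gorenstein, with rational singularities. Its local intersection cohomology is
\[ IH^i_q\cong H^i(\MM(\lambda),\Q)^{W_\mu}, \]
and so vanishes in odd degrees. These statements, and the smooth equivalence with $\NN(\lambda)$, also hold for the scheme of commuting triples of $n\times n$ matrices at any triple defining the module $N$.
\end{corollary}

\begin{remark}
If a quotient is supported at several points, its formal neighbourhood is a product, and the theorem applies to each factor. The theorem does not apply to ideals contained in $\mm^3$. Also, $q$ usually has Kleinian matrices of several types, so different weights can give the same singularity. We do not determine all such coincidences.
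\end{remark}

The first singularity of $\Hilb^n(\C^3)$ appears at $\mm^2$, for $n=4$. Katz \cite{Katz} identified it as the cone over $\Gr(2,6)$; see also \cite{DS}. Hu \cite{Hu} determined the local structure for $n\le7$ from explicit equations. Jelisiejew, Ramkumar and Sammartano \cite{JRS} used linkage to find the same cone at infinitely many further points. In our list this cone is the case $\lambda=4\omega_1$ of type $A_1$. The case $\lambda=6\omega_1$ of type $A_2$ is the singularity at the counterexample to the parity conjecture found in \cite{GGGL}; see Example~\ref{ex:points}. A different $ADE$ correspondence in codimension three, for ideals with small Betti numbers, is due to Guerrieri, Ni and Weyman \cite{GNW}.

On the side of surfaces, Ishii \cite{Ish} described the deformation spaces of reflexive modules on Kleinian singularities in terms of weights. Gustavsen and Ile \cite{GI} and Karmazyn \cite{Kar} studied deformations of the surface together with the module, and we use their work in rank one. We also use the concentrated module of \cite{Gam}. The comparison with quiver varieties in \cite{CGGS,CY} concerns reduced schemes, except for $n\le7$, where Craw and Yamagishi remove this restriction using Hu's results on threefolds. We pass from the surface to the threefold, so we need the comparison with its scheme structure. We prove it in Appendix~\ref{app}, by making the dimension estimate of \cite[Proposition A.1]{CGGS} work over rings with nilpotents.

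A natural next step would be to treat simple elliptic and cusp singularities, which would reach ideals such as $\mm^3$. We leave this open.

\subsection*{Conventions.}
The ground field is $\C$. Quot schemes and GIT quotients carry their natural scheme structures. Two pointed schemes, or formal schemes, are \emph{smoothly equivalent} if their completed local rings become isomorphic after adjoining some formal variables to each. Deformations are taken over Artinian local rings $R$, and we write $S_R=S\otimes R$. Paths are composed from right to left. Roots have $(\alpha,\alpha)=2$, and intersection cohomology starts in degree $0$.

\section{Preliminaries}

Here we recall the facts that we need on preprojective algebras and quiver varieties. We then describe the deformations of a Kleinian singularity equipped with a module of rank one.

\subsection{The preprojective algebra}

The McKay quiver of $\Gamma$ is the double of the extended Dynkin diagram, with vertices $0,1,\dots,s$ and minimal imaginary root $\delta$. Write $\bar a$ for the reverse of an arrow $a$, and choose signs with $\epsilon(\bar a)=-\epsilon(a)$. We identify $\hh$ with $\{\zeta\in\C^{s+1}\mid\zeta\cdot\delta=0\}$, so that $\zeta_i=\alpha_i(\zeta)$ for $i\ge1$.

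Let $\Pi_\hh$ be the path algebra over $\C[\hh]$, modulo the relations
\[ \sum_{\mathrm{h}(a)=i}\epsilon(a)\,a\bar a=\zeta_ie_i , \]
and let $\Pi$ be its fibre at $\zeta=0$. By \cite{CBH}, $\Pi_\hh$ is flat over $\hh$, and $e_0\Pi_\hh e_0$ is commutative. The algebra $\Pi$ is Morita equivalent to $\C[u_1,u_2]\rtimes\Gamma$, and
\[ A\coloneqq e_0\Pi e_0=\C[u_1,u_2]^\Gamma,\qquad M_i=e_0\Pi e_i,\qquad \Pi=\End_A(\Pi e_0). \]
The module $M_i$ has rank $\delta_i$. We use the same symbol for its completion at the origin, and we write $\C_i$ for the vertex simple module at $i$.

Throughout, $k$ denotes a vertex with $\delta_k=1$, and $\mu=\omega_k$, where $\omega_0=0$. These $\mu$ are exactly the smallest dominant weights in the cosets of the root lattice. The group $W_\mu$ is generated by the simple reflections $s_i$ with $i\ne 0,k$.

Put $V_i=\C^{n\delta_i}$ and $G'=\prod_{i\ge1}\GL(V_i)$. Let $\mathcal Z=\Rep(\Pi,n\delta)\times V_k$. Let $\mathcal P$ be the affine scheme that parametrises $A$-module structures on $V_0$ together with an $A$-linear map $M_k\to V_0$. Applying paths to the chosen vector of $V_k$ defines a $G'$-invariant morphism $\mathcal Z\to\mathcal P$.

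\begin{lemma}\label{lem:corner}
The morphism $\mathcal Z\git G'\to\mathcal P$ is an isomorphism of schemes.
\end{lemma}

The proof is independent of the rest of the paper, and is given in Appendix~\ref{app}.

\subsection{Deformed quiver varieties}

Consider either the McKay quiver or its Dynkin subquiver. Given dimension vectors $\bv,\bw$, let $Z_\hh(\bv,\bw)$ be the scheme of tuples $(B,\xi,\eta,\zeta)$ satisfying
\begin{equation}\label{eq:moment}
\sum_{\mathrm{h}(a)=i}\epsilon(a)B_aB_{\bar a}+\xi_i\eta_i=\zeta_i\cdot\mathrm{id}\qquad\text{for all }i.
\end{equation}
Here $B$ is a representation of dimension $\bv$, the maps $\xi_i\colon\C^{\bw_i}\to\C^{\bv_i}$ and $\eta_i\colon\C^{\bv_i}\to\C^{\bw_i}$ are linear, and $\zeta\in\hh$. The group $G_\bv=\prod\GL(\bv_i)$ acts on this scheme.

Following \cite{CB1}, we add a vertex $\infty$, joined to $i$ by $\bw_i$ edges. A point of $Z_\hh(\bv,\bw)$ is then a module of dimension $(1,\bv)$ over a deformed preprojective algebra of the framed quiver. For two $\theta$-stable modules at $\zeta=0$, we have
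\begin{equation}\label{eq:ext}
\dim\Ext^1(E,F)=2\dim\Hom(E,F)-(\dim E,\dim F),
\end{equation}
where the bracket is the Cartan form of the framed quiver \cite{CB3}.

The symplectic slice theorem \cite{Los} gives the following local description; see also \cite[\S4]{CB3} and \cite[\S2.1]{BL}.

\begin{lemma}\label{lem:slice}
Let $F\in Z_\hh(\bv,\bw)$ be a $\theta$-polystable point over $\zeta=0$, with stabiliser $H$. Let $\mathsf m_H$ be the moment map of the symplectic $H$-module $\Ext^1(F,F)$. The formal neighbourhood of $F$ in $Z_\hh(\bv,\bw)\git_\theta G_\bv$ is isomorphic, over $\hh$, to that of the origin in
\[ \{(f,\zeta)\in\Ext^1(F,F)\times\hh\mid \mathsf m_H(f)=\zeta|_{\operatorname{Lie}H}\}\git H. \]
\end{lemma}

\subsection{Deforming a singularity with a module}

Let $X$ be the spectrum of the completion of $A$ at the origin. A deformation of $(X,M_k)$ over $R$ consists of a flat deformation $X_R$ of $X$ and an $R$-flat module $L_R$ on $X_R$ deforming $M_k$.

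Choose a surjection $S\to\OO_X$. As an $S$-module, $M_k$ is the cokernel of a square matrix $\phi$ whose determinant defines $X$. The smallest such matrix has size $1$ if $k=0$, and size $2$ otherwise. Given a deformation, lift the surjection to $S_R$. By flatness, $L_R=\coker\phi_R$ for a lift $\phi_R$ of $\phi$. Moreover,
\begin{equation}\label{eq:det}
X_R=\{\det\phi_R=0\}.
\end{equation}
Indeed, $\det\phi_R$ annihilates $L_R$, which is a line bundle away from the closed point. So $\det\phi_R$ vanishes on the Cohen--Macaulay scheme $X_R$, and it generates the ideal because it does so modulo $\mm_R$.

\begin{proposition}\label{prop:versal}
The pair $(X,M_k)$ has a versal formal deformation $(\mathcal X,\mathcal L)$ over the completion of $\hh/W_\mu$ at $0$. Its pullback to $\hh$ is the completion of $(\Spec e_0\Pi_\hh e_0,\ e_0\Pi_\hh e_k)$.
\end{proposition}

\begin{proof}
This is a combination of known results; compare \cite{Kar}. By \cite{CS,CBH}, $\Spec e_0\Pi_\hh e_0$ is the pullback of the semiuniversal deformation along $\hh\to\hh/W$. This settles the case $k=0$.

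The same references construct the simultaneous resolution $\widetilde{\mathcal X}\to\hh$, as the moduli space of right $\Pi_\hh$-modules of dimension $\delta$ generated at the vertex $0$. The exceptional curve $C_i$ corresponds to the root $\alpha_i$. For $k\ne0$, the tautological line bundle at $k$ has degree $1$ on $C_k$ and degree $0$ on the other curves. Its module of sections is $e_0\Pi_\hh e_k$: on the central fibre this is the McKay correspondence, and it extends to the family by flatness.

Let $Y=\PP(M_k)$. This is a surface cut out by two equations in $\Spec S\times\PP^1$. It is therefore integral, and is the blow-up of $X$ in $M_k$. By \cite{GI}, this blow-up is the partial resolution that extracts only $C_k$.

A deformation $(X_R,L_R)$ gives a deformation $\PP(L_R)$ of $Y$, again cut out by two equations. Conversely, $\OO_Y$ and $\OO_Y(1)$ have no higher cohomology. So $\OO_Y(1)$ extends uniquely to any deformation $Y_R$, and the sections of $\OO_{Y_R}$ and $\OO_{Y_R}(1)$ form a deformation of $(X,M_k)$. The two constructions are mutually inverse, because the natural comparison maps are isomorphisms modulo $\mm_R$.

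By \cite[Theorem 1]{KM}, $Y$ has a versal deformation over $\hh/W_\mu$, whose pullback to $\hh$ is a contraction of $\widetilde{\mathcal X}$. Taking sections of $\OO$ and $\OO(1)$ on it gives the required family.
\end{proof}

\section{Quotients of deformed quiver varieties}\label{sec:quotients}

\subsection{Admissible actions}

Let $\OO$ be a flat noetherian $\C[\hh]$-algebra, and let $\mathfrak a$ be the ideal generated by $\hh^*$. We assume that $\OO$ is either complete local or positively graded, and that $\mathfrak a\neq\OO$. In the graded case we only consider graded automorphisms.

\begin{definition}
An automorphism of $\OO$ is an \emph{admissible lift} of $g\in W_\mu$ if it acts as $g$ on $\C[\hh]$ and trivially on $\OO/\mathfrak a$. An action of $W_\mu$ by admissible lifts is an \emph{admissible action}.
\end{definition}

\begin{lemma}\label{lem:admissible}
If every element of $W_\mu$ has an admissible lift, then an admissible action exists. Any two admissible actions are conjugate.
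\end{lemma}

\begin{proof}
For $m\ge1$, let $\mathcal U_m$ be the group of $\C[\hh]$-linear automorphisms that are trivial modulo $\mathfrak a^m$. The logarithm identifies $\mathcal U_m$ with the space of $\C[\hh]$-linear derivations with image in $\mathfrak a^m$. By the Baker--Campbell--Hausdorff formula, $\mathcal U_m/\mathcal U_{m+1}$ is a complex vector space. We also have $\mathcal U_1=\varprojlim\mathcal U_1/\mathcal U_m$.

The admissible lifts form an extension of $W_\mu$ by $\mathcal U_1$, and admissible actions are its splittings. Since $W_\mu$ is finite, $H^2(W_\mu,\mathcal U_m/\mathcal U_{m+1})$ and $H^1(W_\mu,\mathcal U_m/\mathcal U_{m+1})$ vanish. So we can construct a splitting, and conjugate one splitting to another, by induction on $m$.
\end{proof}

\subsection{The variety $\NN(\lambda)$}

Let $\lambda$ be dominant, and let $\bv,\bw$ be the dimension vectors on the Dynkin quiver given by \eqref{eq:vw}. Set
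\[ \MM_\hh(\lambda)=Z_\hh(\bv,\bw)\git G_\bv , \]
and let $\MM_0(\lambda)$ be its fibre over $0$.

\begin{lemma}\label{lem:flat}
The scheme $Z_\hh(\bv,\bw)$ is integral and flat over $\hh$. Its fibres are integral, and their general points are simple modules.
\end{lemma}

\begin{proof}
Since $\mu$ is a dominant weight of the irreducible representation of highest weight $\lambda$, the central fibre contains a simple module \cite[\S10]{Nak98}. By \cite[Theorem 1.2]{CB1}, that fibre is an integral complete intersection, cut out by \eqref{eq:moment}. The other statements follow from the contracting $\C^\times$-action.
\end{proof}

The next lemma uses Lusztig's reflections \cite{Lus}.

\begin{lemma}\label{lem:reflect}
The coordinate ring of $\MM_\hh(\lambda)$ has an admissible action of $W_\mu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:admissible}, it is enough to lift $s_i$ for $i\ne0,k$. Let $U$ be the direct sum of $\C^{\bw_i}$ and the spaces at the neighbours of $i$. As $(\mu,\alpha_i)=0$, we have $\dim U=2\bv_i$. Write equation \eqref{eq:moment} at $i$ as $ba=\zeta_i$, with $a\colon\C^{\bv_i}\to U$ and $b\colon U\to\C^{\bv_i}$.

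The quotient $Z_\hh(\bv,\bw)\git\GL(\bv_i)$ is reduced by Lemma~\ref{lem:flat}. Its coordinates are $P=ab$, the parameter $\zeta$, and the maps not incident to $i$. As a set, it is defined by
\[ P^2=\zeta_iP,\qquad \tr P=\bv_i\zeta_i, \]
together with the equations \eqref{eq:moment} at the other vertices. The matrix $P$ enters these only at a neighbour $j$ of $i$, where it contributes $-P_{jj}$.

Hence $(P,\zeta)\mapsto(P-\zeta_i,\ s_i\zeta)$ is an automorphism. It commutes with the remaining factors of $G_\bv$, and descends to an admissible lift $\sigma_i$ of $s_i$.
\end{proof}

\begin{definition}
We set $\NN(\lambda)=\MM_\hh(\lambda)/W_\mu$, for any admissible action.
\end{definition}

By Lemma~\ref{lem:admissible}, this does not depend on the choice of action. A $W_\mu$-stable graded complement to $\mathfrak a$ consists of invariants, and it freely generates the coordinate ring of $\MM_\hh(\lambda)$ over $\C[\hh]$. So $\NN(\lambda)\to\hh/W_\mu$ is flat, with central fibre $\MM_0(\lambda)$. Families of this form are familiar from Namikawa's theory of Poisson deformations \cite{Nam}.

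\section{Quot schemes on the threefold and on the singularity}

Fix $q\colon S^r\to N$ with a Kleinian matrix $\phi$, and identify $\OO_X$ with the completion of $A$. The module $\coker\phi$ is maximal Cohen--Macaulay of rank one on $X$. It is thus isomorphic to $M_k$ for some $k$ with $\delta_k=1$, and $N$ is a quotient of $M_k$.

Let $(\mathcal X,\mathcal L)$ be the family of Proposition~\ref{prop:versal}, and let $\mathcal Q$ be the completion of its relative Quot scheme at $N$. An $R$-point of $\mathcal Q$ consists of an $R$-point $\beta$ of the base and an $R$-flat quotient $N_R$ of $\beta^*\mathcal L$ deforming $N$.

\subsection{Moving from the threefold to $\mathcal Q$}

\begin{proposition}\label{prop:threefold}
The scheme $\Quot^n(\OO_T^r)$ at $q$ is smoothly equivalent to $\mathcal Q$.
\end{proposition}

\begin{proof}
Let $\mathcal E(R)$ be the groupoid of $R$-flat $S_R$-modules deforming $N$, in which changes of coordinates are allowed. That is, a morphism consists of an $R$-automorphism of $S_R$ and a compatible isomorphism of modules, both trivial modulo $\mm_R$.

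Lift $\phi$ to a presentation $\Phi$ of $\mathcal L$. Then both $\mathcal Q$ and the completion of the Quot scheme map to $\mathcal E$. Any two versal formal objects of $\mathcal E$ are smoothly equivalent \cite[Tag 06T5]{stacks}, so it suffices to show that both maps are smooth.

Let $R'\to R$ be a surjection. Automorphisms of $S_R$ lift to $S_{R'}$. We may therefore start from an $R$-point with module $N_R$, and a flat lift $N_{R'}$ of this $S_R$-module. The surjection $S_R^r\to N_R$ lifts to a surjection $q'\colon S_{R'}^r\to N_{R'}$. This proves smoothness for the Quot scheme.

Now suppose that the $R$-point is $(\beta,N_R)\in\mathcal Q(R)$. The kernel of $q'$ surjects onto the kernel of $S_R^r\to N_R$. So we can lift $\beta^*\Phi$ to a matrix $\phi'$ with $q'\circ\phi'=0$. By \eqref{eq:det}, the pair $(\{\det\phi'=0\},\coker\phi')$ is a deformation over $R'$ that extends $\beta^*(\mathcal X,\mathcal L)$.

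By versality, this pair is isomorphic to $\beta'^*(\mathcal X,\mathcal L)$ for some lift $\beta'$ of $\beta$, by an isomorphism that is the identity over $R$. The isomorphism of surfaces lifts to an automorphism $g$ of $S_{R'}$ that is the identity over $R$. Transporting $N_{R'}$ by $g$ gives a quotient of $\beta'^*\mathcal L$. This is a point of $\mathcal Q(R')$ that lifts $(\beta,N_R)$, and its image in $\mathcal E(R')$ is isomorphic to $N_{R'}$ by an isomorphism trivial over $R$.
\end{proof}

\subsection{Moving from $\mathcal Q$ to a quiver variety}

Let $\widetilde K\subset\Pi e_k$ be the largest submodule such that $e_0\widetilde K$ is the kernel of $M_k\to N$. Set $\widetilde N=\Pi e_k/\widetilde K$. This is the unique quotient of $\Pi e_k$ that extends $N$ and has no submodule $\C_i$ with $i\ge1$. It is supported at the origin. Define $\bv=\sum_{i\ge1}\bv_i\alpha_i$ by
\begin{equation}\label{eq:defv}
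\dim\widetilde N=n\delta-\bv .
\end{equation}

\begin{proposition}\label{prop:surface}
The weight $\lambda=\mu+\bv$ is dominant, and $p=2n-(\lambda,\lambda)+(\mu,\mu)$ is nonnegative. The formal scheme $\mathcal Q\times_{\hh/W_\mu}\hh$ is isomorphic, over $\hh$, to the completion of $\C^p\times\MM_\hh(\lambda)$ at the origin.
\end{proposition}

\begin{proof}
Take the McKay quiver with dimension vector $n\delta$ and a one-dimensional framing at $k$. Let $\theta_0$ be the stability parameter with value $-n$ at $\infty$, value $1$ at $0$, and value $0$ elsewhere. A module is $\theta_0$-semistable exactly when the submodule generated at $\infty$ contains $V_0$. Let $\mathfrak F\to\hh$ be the GIT quotient, and let $\mathfrak F'\subset\mathfrak F$ be the closed subscheme obtained by imposing $\eta=0$.

Passing to $V_0$ defines a morphism over $\hh$,
\[ \psi\colon\mathfrak F'\to\Quot^n(e_0\Pi_\hh e_k/\hh). \]
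By Proposition~\ref{prop:versal}, the completion of the target at $N$ is $\mathcal Q\times_{\hh/W_\mu}\hh$. The restriction of $\psi$ to the central fibres is an isomorphism. To see this, restrict Lemma~\ref{lem:corner} to the open set where $M_k\to V_0$ is surjective, and divide by $\GL(V_0)$.

Let $F$ be the polystable module corresponding to $N$. Its stable summand $E$ at the vertex $\infty$ contains all of $V_0$; this is the concentrated module of \cite{Gam}. Stability shows that $E$ is $\widetilde N$ with its framing vector. The other summands are simple modules over a preprojective algebra of Dynkin type, so they are vertex simples. Hence
\[ F=E\oplus\bigoplus_{i\ge1}\C_i^{\oplus\bv_i}, \]
with stabiliser $G_\bv$. Formula \eqref{eq:ext} gives
\[ \dim\Ext^1(E,\C_i)=(\mu+\bv,\alpha_i),\qquad \dim\Ext^1(E,E)=2n-2(\mu,\bv)-(\bv,\bv)=p . \]
So $\lambda$ is dominant and $p\ge0$. By Lemma~\ref{lem:slice}, the completion of $\mathfrak F$ at $F$ is that of $\C^p\times\MM_\hh(\lambda)$. It is reduced and flat over $\hh$ by Lemma~\ref{lem:flat}.

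We claim that $\mathfrak F'$ and $\mathfrak F$ have the same closed points. Since $\zeta\cdot\delta=0$ and $k$ is an extending vertex, every module of dimension $(1,n\delta)$ has the vertex simple at $\infty$ as a composition factor \cite[\S5]{CB2}. So all nontrivial cycles at $\infty$ act by zero, and $\eta$ vanishes on the submodule generated at $\infty$. In a polystable module, this submodule is the only summand that meets $\infty$. Thus $\eta=0$, which proves the claim. As $\mathfrak F$ is reduced at $F$, the two schemes agree near $F$.

Finally, consider the map of completed local rings induced by $\psi$. It is an isomorphism modulo $\hh^*$, and so it is surjective. Its target is flat over $\hh$, so its kernel vanishes modulo $\hh^*$. By Nakayama's lemma, the kernel is zero.
\end{proof}

\begin{lemma}\label{lem:weight}
The weight $\mu+\bv$ is the weight of $(q,\phi)$ in the sense of Definition~\ref{def:kleinian}.
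\end{lemma}

\begin{proof}
We complete at the origin. The algebra $\Pi$ has global dimension $2$, so $\widetilde K$ has a minimal projective resolution $0\to F_1\to F_0\to\widetilde K\to0$. Let $i\ge1$. By Serre duality,
\[ \Ext^1(\widetilde K,\C_i)=\Ext^2(\widetilde N,\C_i)=\Hom(\C_i,\widetilde N)^*=0 . \]
So $F_1$ is a sum of copies of $\Pi e_0$. The multiplicity of $\Pi e_i$ in $F_0$ is then the Euler characteristic
\[ \chi(\widetilde K,\C_i)=(\mu,\alpha_i)-(n\delta-\bv,\alpha_i)=(\mu+\bv,\alpha_i). \]
Multiplying the resolution by $e_0$ writes $K$ as the quotient of $e_0F_0$ by a free $\OO_X$-module. Therefore $K$ and $e_0F_0$ have the same second syzygy, up to free summands. Each $M_i$ with $i\ge1$ is its own second syzygy \cite{Eis}, and the lemma follows.
\end{proof}

\section{Proof of the main theorem}

\subsection{The local model}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
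Let $\OO$ be the coordinate ring of $\mathcal Q\times_{\hh/W_\mu}\hh$. The action of $W_\mu$ on the second factor is admissible, and its quotient is $\mathcal Q$.

By Proposition~\ref{prop:surface} and Lemma~\ref{lem:weight}, $\OO$ is also the completed local ring of $\C^p\times\MM_\hh(\lambda)$. Lemma~\ref{lem:reflect} thus gives a second admissible action, whose quotient is the completion of $\C^p\times\NN(\lambda)$.

The two actions are conjugate by Lemma~\ref{lem:admissible}, so the two quotients are isomorphic. Now apply Proposition~\ref{prop:threefold}. The inequality in the theorem is $p\ge0$.
\end{proof}

\subsection{Every weight occurs}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Write $\lambda=\mu+\bv$ with $\mu=\omega_k$, and put $n=(\mu,\bv)+\frac12(\bv,\bv)$. Let $\Lambda_k$ be the affine fundamental weight at $k$, which has level one. Translation by $\bv$ in the affine Weyl group sends $\Lambda_k$ to $\Lambda_k-(n\delta-\bv)$. This is therefore a weight of the integrable representation of highest weight $\Lambda_k$. By \cite[Theorem 10.2]{Nak98}, the corresponding Lagrangian quiver variety is nonempty. In other words, $\Pi e_k$ has a nilpotent quotient $F$ of dimension $n\delta-\bv$.

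Set $N=e_0F$, a quotient of $M_k$ of length $n$. A minimal presentation $\phi$ of $M_k$ over $S$ has size $r=1$ if $k=0$, and $r=2$ otherwise. It is a Kleinian matrix for $S^r\to M_k\to N$. Let $\lambda'=\mu+\bv'$ be its weight.

The module $\widetilde N$ is a quotient of $F$, so $\nu=\bv'-\bv$ is a sum of simple roots. By part (1) and the choice of $n$,
\[ 0\ge(\lambda',\lambda')-(\lambda,\lambda)=2(\lambda,\nu)+(\nu,\nu). \]
Since $\lambda$ is dominant, this forces $\nu=0$.
\end{proof}

\subsection{Intersection cohomology}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The Quot scheme of $\C^3$ is the quotient, by a free action of $\GL_n$, of the scheme of commuting triples with $r$ generating vectors. So it is smoothly equivalent to the scheme of commuting triples. By Artin approximation, all properties in the statement are invariant under smooth equivalence. We may thus work with $\NN(\lambda)$.

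The variety $\MM_0(\lambda)$ has symplectic singularities \cite{BS}, so it is normal and Gorenstein with rational singularities. The same holds for the total space $\NN(\lambda)$ of its deformation over the smooth base $\hh/W_\mu$, by \cite{Elk}.

For intersection cohomology we follow Lusztig \cite{Lus}. Let $\pi$ be the projective morphism onto $\MM_\hh(\lambda)$ given by a generic stability parameter. Over each $\zeta\in\hh$ it is a symplectic resolution by Lemma~\ref{lem:flat}, and hence semismall \cite{Kal}. Over a general $\zeta$ it is an isomorphism. So $\pi$ is a small resolution, and $R\pi_*\Q$ is the intersection complex of $\MM_\hh(\lambda)$.

The stalk of this complex at the vertex is $H^*(\MM(\lambda),\Q)$, which in this way acquires the Springer action of $W_\mu$. The intersection complex of the finite quotient $\NN(\lambda)$ is obtained by taking invariants. The odd cohomology of $\MM(\lambda)$ vanishes by \cite[Theorem 7.3.5]{Nak01}.
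\end{proof}

\subsection{Existence of Kleinian matrices}

\begin{proposition}\label{prop:lct}
Let $I\subset S$ be an $\mm$-primary ideal. If $\lct(I)>1$, then $I$ contains the equation of a Kleinian singularity. This is the case whenever $I$ has colength at most $9$.
\end{proposition}

\begin{proof}
Take a log resolution $T'\to T$ of $I$ that is an isomorphism away from the point, and write $I\OO_{T'}=\OO(-F)$. The inequality $\lct(I)>1$ says that $K_{T'/T}-F$ is effective. A general element of $I$ defines a normal surface $X$, whose strict transform $X'$ is smooth by Bertini's theorem. By adjunction, $K_{X'/X}=(K_{T'/T}-F)|_{X'}$ is effective. So $X$ is Kleinian or smooth. If it is smooth, we may assume that $z\in I$, and then $xz+y^m\in I$ for large $m$.

Now suppose that $\lct(I)\le1$. By semicontinuity, the same holds for a monomial initial ideal of $I$. Howald's formula \cite{How} gives weights $0<c_1\le c_2\le c_3$ on the variables, suitably ordered, such that every monomial of this ideal has weight at least $c_1+c_2+c_3$. The nine monomials
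\[ 1,\ x,\ y,\ z,\ x^2,\ xy,\ y^2,\ xz,\ yz \]
have smaller weight. So does $x^3$ if $c_1<c_3$, and so does $z^2$ if $c_1=c_3$. The colength is therefore at least $10$.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:sheet}
Take $\lambda=lm\,\omega_1$ in type $A_{l-1}$. We claim that $\NN(\lambda)$ is the closure $\Sigma_{l,m}\subset\mathfrak{sl}_{lm}$ of the set of matrices with $l$ eigenspaces, each of dimension $m$.

Let $\Xi$ be the traceless part of $\eta_1\xi_1$. Its entries generate the coordinate ring of $\MM_0(\lambda)$ by \cite{KP}. Together with $\hh^*$, they therefore generate that of $\MM_\hh(\lambda)$. Every $\sigma_i$ fixes $\Xi$, so the $\sigma_i$ define an admissible action, with invariants generated by $\Xi$ and $\C[\hh]^W$. For general $\zeta$, the matrix $\eta_1\xi_1$ is semisimple with eigenvalues $0,\zeta_1,\zeta_1+\zeta_2,\dots$, each of multiplicity $m$. So the traces of the powers of $\Xi$ generate $\C[\hh]^W$, and the claim follows.

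By Theorem~\ref{thm:main}, the cone $\Sigma_{l,m}$ is a singularity of $\Hilb^n(T)$ for $n=m^2\binom l2$. It spans $\mathfrak{sl}_{lm}$ and has codimension $l(m^2-1)$ there. So at such a point, the dimension of the tangent space exceeds that of the Hilbert scheme by $l(m^2-1)$.
\end{example}

\begin{example}\label{ex:points}
When $\Gamma$ is cyclic, $\widetilde K$ is an ideal of $\C[u_1,u_2]$, and \eqref{eq:defv} makes weights easy to compute.
\begin{enumerate}
\item The ideal $\mm^2$ contains $xz-y^2$. Here $\widetilde K=(u_1,u_2)^3$ and $\dim\widetilde N=(4,2)$, so $\lambda=4\omega_1$. Under $\mathfrak{sl}_4\cong\bigwedge^2\C^6$, the variety $\Sigma_{2,2}$ is the cone over $\Gr(2,6)$. This recovers Katz's result. Since $\mm^2$ contains every Kleinian equation, the same singularity appears among the $\NN(\lambda)$ in every type.
\item The ideal $(xz-y^3)+(x,y^2,yz,z^2)^2$ of \cite{GGGL} has colength $12$. Put $x=u_1^3$, $y=u_1u_2$, $z=u_2^3$, and give $u_1,u_2$ the degrees $2,1$. Then $K$ consists of the invariants of order at least $12$, and $\widetilde K$ of all elements of order at least $10$. We get $\dim\widetilde N=(12,8,10)$ and $\lambda=6\omega_1$. The singularity is thus $\Sigma_{3,2}\subset\mathfrak{sl}_6$. Its codimension $9$ accounts for the tangent space of dimension $45=36+9$ found in \cite{GGGL}.
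\item The quotient $S^2\to\C^2$ has the Kleinian matrix $\left(\begin{smallmatrix}x&y\\y&z\end{smallmatrix}\right)$. Here $\widetilde K=(u_1,u_2)^2$ and $\lambda=3\omega_1$. The group $W_\mu$ is trivial, and $\NN(\lambda)$ is the variety of $3\times3$ matrices of rank at most one. This agrees with the familiar description of commuting triples in $\mathfrak{sl}_2$.
\end{enumerate}
\end{example}

\appendix
\section{The dimension estimate over nonreduced rings}\label{app}

This appendix contains the proof of Lemma~\ref{lem:corner}. The idea is to describe points of $\mathcal Z\git G'$ by their traces, and to replace the dimension of a vector space by the degree of a formal determinant.

\subsection{Traces}

Let $\Pi'$ be obtained from $\Pi$ by adding a vertex $\infty$ and one arrow $\infty\to k$, with no new relations. Put $e=e_0+e_\infty$, and let $d_i=n\delta_i$ and $d_\infty=1$. Then $\mathcal Z=\Rep(\Pi',d)$, and $\mathcal P$ is the scheme of representations of $e\Pi'e$ on $V_0\oplus\C$.

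Let $\cA$ be obtained by freely adjoining the matrix algebra $\End(V_0\oplus\C)$ to $\Pi'$, identifying its two projections with $e_0$ and $e_\infty$. Up to conjugacy, this matrix algebra acts in only one way on a space of dimension $n+1$. So $\mathcal Z\git G'$ is the affine quotient of the scheme of $d$-dimensional representations of $\cA$.

Let $R$ be a commutative $\C$-algebra. A \emph{trace} is a linear map $\tau\colon\cA\to R$ that vanishes on commutators and has $\tau(e_i)=d_i$. We extend it to square matrices by summing over the diagonal. For a matrix $g$ of formal power series over $\cA$ with constant term $1$, set
\[ D(g)=\exp\tau(\log g). \]
Then $D(gh)=D(g)D(h)$ by the Baker--Campbell--Hausdorff formula, and $D(1+gh)=D(1+hg)$ whenever $g$ or $h$ has no constant term.

By Procesi's theorems \cite{Pro76,Pro87}, the ring $\C[\mathcal Z]^{G'}$ is generated by traces of elements of $\cA$. Its $R$-points are exactly the traces $\tau$ such that
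\begin{equation}\label{eq:CH}
D(1+ty)\text{ is a polynomial in $t$ of degree at most }\textstyle\sum_i d_i,\quad\text{for all }y\in\cA.
\end{equation}

Write $\tr_A\colon\Pi=\End_A(\Pi e_0)\to A$ for the trace at the generic point. It takes values in $A$ because $A$ is normal. It is the identity on $e_0\Pi e_0$, and $\tr_A(e_i)=\delta_i$.

\subsection{Surjectivity of $\C[\mathcal P]\to\C[\mathcal Z]^{G'}$}

For $k=0$ this is shown in \cite{CY}. In general, the trace of a cycle through $0$ or $\infty$ is a function on $\mathcal P$. All other cycles lie in $\Pi$. Every nontrivial element of $\Gamma$ fixes only the origin, so $\tr_A$ identifies the positive degree part of $\Pi/[\Pi,\Pi]$ with that of $A$. Thus any nontrivial cycle in $\Pi$ is congruent to an element of $e_0\Pi e_0$ modulo commutators, and surjectivity follows.

\subsection{Injectivity}

Give the arrows of $\Pi'$ degree $1$ and the matrix algebra degree $0$. This makes $\C[\mathcal P]$ positively graded. Fix an integer $\ell$, and set $R=\C[\mathcal P]/\C[\mathcal P]_{>\ell}$. It suffices to show that the quotient map to $R$ factors through $\C[\mathcal Z]^{G'}$, for every $\ell$.

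The tautological representation of $e\Pi'e$ on $R^{n+1}$ extends to $e\cA e$. We extend its trace to $\cA$ as follows. On $\Pi$, let $\tau$ be $\tr_A$ followed by the trace on $V_0\otimes R$. Set $\tau(e_\infty)=1$, and let $\tau$ vanish on the nontrivial paths of $\Pi'$ that start at $\infty$. For a word with matrix units $E_1,\dots,E_m$ and paths $p_0,\dots,p_m$ in $\Pi'$, set
\[ \tau(p_0E_1p_1\cdots E_mp_m)=\tr_{R^{n+1}}\bigl(E_1p_1\cdots E_m\cdot ep_mp_0e\bigr). \]
These formulas are cyclically invariant. They respect the relations among the matrix units, since these hold on $R^{n+1}$. So $\tau$ is a trace, and it preserves degrees. The coordinate functions of $\mathcal P$ are the values $\tau(Ep)$ with $p\in e\Pi'e$. It therefore only remains to prove \eqref{eq:CH}.

Let $\cA_+$ be the ideal generated by $e$ and the arrows, so that $\cA=\cA_+\oplus\bigoplus_{i=1}^s\C e_i$. Call an integer $m_j\ge0$ a \emph{bound at $j$} if $D(1+ty)$ has degree at most $m_j$ for all $y\in e_j\cA_+e_j$. Since $D$ is a true determinant on $e\cA e$, the numbers $m_0=n$ and $m_\infty=1$ are bounds. For $1\le i\le s$, the elements of $e_i\cA_+e_i$ have positive degree, so $\ell$ is a bound. Being a bound is a polynomial identity, so it persists when $y$ has coefficients in a power series ring.

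\begin{lemma}\label{lem:degree}
Let $m_j$ be bounds, and let $j_1,\dots,j_p$ be vertices. Let $y$ be a matrix of linear forms in variables $t,t'$, whose $(a,b)$ entry has coefficients in $e_{j_a}\cA_+e_{j_b}$. Let $z=\operatorname{diag}(z_1,\dots,z_p)$ with $z_a\in1+\C t$. Then
\[ D(z+y)\prod_a z_a^{\,m_{j_a}-d_{j_a}} \]
is a polynomial in $t,t'$ of total degree at most $\sum_am_{j_a}$.
\end{lemma}

\begin{proof}
First let $y$ be a constant matrix of the same shape, and let $\mathbf t=\operatorname{diag}(t_1,\dots,t_p)$ be a matrix of variables. Taking the Schur complement at the $a$th diagonal entry gives
\[ D(1+\mathbf ty)=D(g)\,D(1+t_ay'), \]
where $g$ and $y'$ do not involve $t_a$, and $y'$ has coefficients in $e_{j_a}\cA_+e_{j_a}$. So $D(1+\mathbf ty)$ has degree at most $m_{j_a}$ in $t_a$. That is,
\[ D(1+\mathbf ty)=\sum_{0\le l_a\le m_{j_a}}c_{\mathbf l}(y)\prod_at_a^{l_a}, \]
where $c_{\mathbf l}$ is homogeneous of degree $\sum l_a$ in $y$.

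Now let $y$ be as in the statement, and substitute $t_a=z_a^{-1}$. Since $D(z)=\prod z_a^{d_{j_a}}$, the expression in the lemma equals $\sum_{\mathbf l}c_{\mathbf l}(y)\prod_az_a^{m_{j_a}-l_a}$. This has the required degree.
\end{proof}

\begin{lemma}\label{lem:bound}
For every vertex $i$, the number $d_i$ is a bound at $i$.
\end{lemma}

\begin{proof}
Keep $m_0=n$ and $m_\infty=1$, and let $m_i$ be the least bound for $1\le i\le s$. Fix such a vertex $i$. Let $b$ be the row of arrows with head $i$, and let $j_1,\dots,j_p$ be their tails. Let $a$ be the column of the reverse arrows, with their signs, and with entry $0$ at the vertex $\infty$. The preprojective relation says that $ba=0$.

Any $y\in e_i\cA_+e_i$ can be written as $y=bxa$ for a matrix $x$ over $\cA$. No vertex in $\{1,\dots,s\}$ occurs twice among the tails, so $x$ is diagonal modulo $\cA_+$. Using $ba=0$, we find
\begin{align*}
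D(1-tx+t'ab)&=D(1-tx)\,D\bigl(1+t'b(1-tx)^{-1}a\bigr)\\
&=D(1-tx)\,D\bigl(1+tt'(y+t\,bx^2a+\cdots)\bigr).
\end{align*}
The coefficient of $(tt')^l$ on the right is the coefficient of $t^l$ in $D(1+ty)$. This remains true after multiplying by any series in $t$ with constant term $1$. By Lemma~\ref{lem:degree}, applied to the left side, the coefficient vanishes if $2l>m_{j_1}+\dots+m_{j_p}$. Hence
\[ 2m_i\le(\mu,\alpha_i)+\sum_{j\to i}m_j, \]
where the sum is over the arrows of the McKay quiver.

Put $\nu=\sum_{i=1}^s(d_i-m_i)\alpha_i$. Since $2d_i=\sum_{j\to i}d_j$ and $d_0=m_0$, these inequalities say that $\mu+\nu$ is dominant. But $\mu$ is the smallest dominant weight in its coset. So $\nu$ is a sum of simple roots, which means that $m_i\le d_i$ for all $i$.
\end{proof}

Finally, regard $y\in\cA$ as the matrix $(e_iye_j)$, indexed by all vertices. It is diagonal modulo $\cA_+$. Lemma~\ref{lem:degree}, with the bounds $m_j=d_j$, now gives \eqref{eq:CH}. This proves Lemma~\ref{lem:corner}. \qed

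\end{document}
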